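\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\K}{\mathbb K}\newcommand{\LL}{\mathbb L}
\newcommand{\cP}{\mathcal P}\newcommand{\cA}{\mathcal A}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\mathfrak p}\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\epsilon}
\newcommand{\tmix}{T_{\rm mix}}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Ent}{Ent}

\title[Glauber dynamics of tilings]{Sampling domino and lozenge tilings via Glauber dynamics: arbitrary domains and the $L^2\log L$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
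\begin{abstract}
We study the mixing time $\tmix$ of the single-flip Glauber dynamics on domino or lozenge tilings of a domain of diameter $L$. Laslier and Toninelli proved that $cL^2\le\tmix\le L^{2+o(1)}$ when the boundary height is almost planar, as it is for the $2L\times2L$ square. We show that in this case $\tmix$ is of order exactly $L^2\log L$. We also remove the assumption on the boundary: in every domain, $\tmix=O(L^2\log^5L)$ for dominos and $\tmix=O(L^2\log^7L)$ for lozenges. The main tool is a covariance inequality for increasing functions, which requires no information on the limit shape.
\end{abstract}
\maketitle

\section{Introduction}

Domino and lozenge tilings are perfect matchings of the square and hexagonal lattices, and their height functions are discrete surfaces. Their Glauber dynamics rotates the dimers around each face at rate one, whenever this is possible. On the diffusive scale the surface is expected to follow an anisotropic mean curvature flow \cite{Sp}. In a domain of diameter $L$, a deviation from equilibrium should therefore be halved in a time of order $L^2$. The initial deviation can be of order $L$, which suggests a mixing time of order $L^2\log L$.

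\subsection{Informal presentation of the results}
The boundary height is called \emph{almost planar} if it is within bounded distance of a plane of non-extremal slope. Precise statements are in Section~\ref{s:dyn}.

\begin{theorem}\label{t:inf}
Consider tilings of a domain of diameter $L$.
\begin{enumerate}
\item[(i)] For every simply connected domain, $\tmix\le CL^2(\log L)^5$ for dominos and $\tmix\le CL^2(\log L)^7$ for lozenges, where $C$ is universal.
\item[(ii)] If the domain is the dilation of a fixed open set with rectifiable boundary, and the boundary height is almost planar, then for both models
\[cL^2\log L\le\tmix\le CL^2\log L.\]
\end{enumerate}
\end{theorem}

Part (i) covers the Aztec diamond and all polygons. Part (ii) covers the $2L\times2L$ square, and gives the order of magnitude conjectured in \cite{LT1}. That conjecture also asserts that $\tmix/(L^2\log L)$ converges, which we do not prove. We also leave open whether the extra logarithms in (i) can be removed. The square-hexagon lattice, which is treated in \cite{LT1}, is not considered here.

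\subsubsection{Earlier work}
Polynomial bounds in general domains go back to Luby, Randall and Sinclair \cite{LRS} and Randall and Tetali \cite{RT}. They rest on a non-local dynamics that moves whole towers of cubes. Wilson \cite{Wi} showed that for lozenge tilings of the hexagon this non-local dynamics mixes in time of order $L^2\log L$. For the Glauber dynamics of lozenges, his method and censoring give $L^{4+o(1)}$ \cite{CMST}.

The exponent $2$ was known only under assumptions on the limit shape. For almost planar boundary heights, Caputo, Martinelli and Toninelli \cite{CMT} obtained $O(L^2\log^{12}L)$ for lozenges, and Laslier and Toninelli \cite{LT1} obtained $cL^2\le\tmix\le L^{2+o(1)}$ for both models. For lozenges, the bound $L^{2+o(1)}$ was extended to smooth limit shapes in \cite{LT2,LT3}, and recently to the hexagon by Aggarwal and Toninelli \cite{AT}. General domains were an open problem; see \cite{To,AT}. The order $L^2\log L$ is known for one-dimensional interfaces \cite{La} and for the lattice free field \cite{GG}. To our knowledge, neither inequality in (ii) was known for the Glauber dynamics of a tiling model.

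\subsection{Outline of the proof and what is new}
We use as barriers the measures tilted by the volume $V$, with a tilt that decreases in time. Limit shapes of such measures serve as barriers in \cite{AT}. Here the comparison is made between the measures themselves. It reduces to an inequality of the form
\[\Cov(f,V)\le L^2(\log L)^C\sum_x\pi(\partial_xf)\qquad(f\text{ increasing}),\]
where $\partial_xf$ is the effect of a single flip. If flips are replaced by towers in a fixed direction, this follows from FKG and a weighted version of the volume computations of \cite{LRS,Wi,LT1}. The difficulty is that towers can be long. We show that long towers in different directions cannot be likely in the same region. We then average $f$ in stages, using at each stage directions in which towers are short.

For the upper bound in (ii) we truncate towers at a constant length, and control the error by a second moment estimate. A mesoscopic cap then erodes on the sharp time scale, and we iterate as in \cite{CMT}. A multiscale entropy estimate, in the spirit of \cite{LY}, handles non-extremal initial conditions. For the lower bound we show that a bump loses only a constant fraction of its height in time $cL^2$.

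\subsection{Organization of the paper}
Sections~\ref{s:back} and~\ref{s:dyn} contain the definitions, equilibrium estimates and precise theorems. Section~\ref{s:tow} proves the covariance inequality. Parts (i) and (ii) are proved in Sections~\ref{s:gen} and~\ref{s:pl}. The equilibrium estimates, which are needed only for (ii), are proved in the appendix. The constants $c,C>0$ may change from line to line.

\section{Background on tilings}\label{s:back}

\subsection{Tilings as stacks of cubes}
For lozenges let $d=3$ and $\K=\Z^3$. For dominos let $d=4$ and
\[\K=\{n\in\Z^4:\chi(n)\in\{0,1\}\},\qquad\chi(n)=n_1-n_2+n_3-n_4.\]
Elements of $\K$ are called \emph{cubes}. They are ordered coordinatewise, and the order is generated by the \emph{covers} $(n,n+e_i)$. Let $\one=(1,\dots,1)$. The faces of the lattice $G$ are the classes $[n]$ modulo $\one$; for dominos, $[n]=(n_1-n_3,n_2-n_4)$. The edges of $G$ are the classes of covers, and the class of $(n,n+e_i)$ has \emph{type} $i$.

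An \emph{ideal} is a down-closed set $I\ne\emptyset,\K$. Its height $h$ at a face is $\sum_in_i/d$, where $n$ is the top cube of $I$ over that face. For the edge $e$ given by $(n,n+e_i)$,
\[h([n+e_i])-h([n])=1/d-1_e,\]
where $1_e\in\{0,1\}$ indicates a dimer. This is the usual correspondence between height functions and perfect matchings. A rotation adds or removes one cube.

Besides translations, we use the following symmetries of $\K$: coordinate permutations for lozenges, and $n_1\leftrightarrow n_3$, $n_2\leftrightarrow n_4$, $n\mapsto(n_2+1,n_1,n_4,n_3)$ for dominos. In both cases $n\mapsto e_1-n$ reverses the order.

Put $(u,v)=(e_1,e_2)$ for lozenges and $(u,v)=(e_1+e_2,e_2+e_3)$ for dominos. We use $[u],[v]$ as a basis of the plane. They generate a lattice $\LL\cong\Z^2$ of faces, and every face is in $\LL$ or adjacent to it. Let $B_r$ be the set of faces in $[-r,r]^2$.

A \emph{plane} $\p$ is an affine function whose slope lies in the interior of the Newton polygon. Equivalently, $\p$ is within bounded distance of $\bar h_p([n])=\sum_i(1/d-p_i)n_i$ for a positive probability vector $p$. For dominos we make $p$ unique by requiring $\sin\pi p_1\sin\pi p_3=\sin\pi p_2\sin\pi p_4$. The ideals $\{p\cdot n\le\text{const}\}$ approximate $\p$ within $O(1)$.

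\subsection{Systems and tilted measures}
A \emph{system} is a set of ideals $\Omega=\{I:I_-\subset I\subset I_+\}$ with $\cP=I_+\setminus I_-$ finite. It has \emph{size} $N$ if, after a translation, $\cP\subset[-N/10,N/10]^d$. We always take $N$ large. The \emph{depth} $D\le N$ is the maximal length of a chain in $\cP$. The volume is $V(I)=|I\cap\cP|$.

The height functions that agree with a given $h_m$ outside a set of faces $G'$ of diameter $L$ form a system $\Omega_{m,G'}$ of size $O(L)$. This remains true with any floor and ceiling. If $G'$ is simply connected, $\Omega_{m,G'}$ is the set of all tilings of the corresponding domain.

A \emph{tilt} is a function $\beta$ on faces. It defines the measure $\pi(I)\propto\exp\sum_{y\in I\cap\cP}\beta([y])$. We use the following special case of \cite[Theorem 1.3]{HKS}.

\begin{theorem}\label{t:hks}
Let $T:\Z^2\to\Z$ be non-decreasing in both variables, with $T(a+1,b+1)=T(a,b)+1$, and let it act coordinatewise on $\Z^n\times\Z^n$. If non-negative functions satisfy $f_1(x)f_2(y)\le f_3(T(x,y))f_4(x+y-T(x,y))$ for all $x,y$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.
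\end{theorem}

The case $T=\min$ is the four functions theorem \cite{AD}, which gives $\pi(E)\pi(E')\le\pi(E\wedge E')\pi(E\vee E')$. We also use its standard consequences. The FKG inequality holds for $\pi$ conditioned on any sublattice, and $\pi$ increases stochastically with $\beta$, the boundary values, the floor and the ceiling.

\subsection{Equilibrium estimates near a plane}
Let $H=\log^3L$. An event holds \emph{w.o.p.} if it fails with probability $O(L^{-k})$ for every $k$. The estimates below hold for large $L$, uniformly over planes $\p$ with slope in a compact set and over
\[\sqrt L\le r\le L^2,\qquad\log^4L\le A\le r^{1/5}.\]
Write $\tilde h=h-\p$, and call $h$ \emph{flat} if $|\tilde h|\le H$ on $B_{5r}$. Let $\mu$ be the translation invariant Gibbs measure of \cite{KOS} with the slope of $\p$. We fix its height within $1$ of $\p$ at a corner of $B_{5r}$.

\begin{lemma}\label{l:flat}
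Under $\mu$, $h$ is flat w.o.p. If $G'\subset B_{L^2}$ and $h_m\le\p$ on the faces adjacent to $G'$, then $h\le\p+2H$ on $G'$ w.o.p.\ under the uniform measure. The analogous lower bound also holds.
\end{lemma}

For flat $\xi$, the \emph{box system} $\Omega^\xi$ consists of the $h$ with $h=\xi$ outside $B_r$ and $-3H\le\tilde h\le3A$ on $B_r$. Its uniform measure is $\pi^\xi$. Put $F(A,K)=\{\tilde h\ge A\text{ on }K\}$. When we translate a box system by an element of $\LL$, its plane can be matched to a given parallel plane within $1$. Such bounded errors are absorbed without comment.

\begin{lemma}\label{l:box}
\begin{enumerate}
\item[(a)] For every function $\phi\ge0$ there is a flat $\xi$ with $\pi^\xi(\phi)\le4\mu(\phi)$.
\item[(b)] There is $c_0\in(0,1/4)$ such that, for all flat $\xi$, the event $F=F(A,B_{c_0r})$ has probability at least $1/2$ in $\Omega^\xi$ under any tilt $\beta\ge CA/r^2$. Moreover $\pi^\xi(F)\ge e^{-CA^2}$.
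\end{enumerate}
\end{lemma}

A \emph{direction} is a set $\alpha=\{i\}$ for lozenges, or $\alpha=\{i,i+1\}$ with indices mod $4$ for dominos. Let $u_\alpha=\sum_{i\in\alpha}e_i$. For $x\in\LL$,
\[h(x+[u_\alpha])-h(x)=|\alpha|/d-\eta_\alpha(x),\qquad\eta_\alpha(x)\in\{0,1\}.\]
A \emph{free segment} of length $k$ is a sequence $x,x+[u_\alpha],\dots,x+k[u_\alpha]$ such that $\eta_\alpha=0$ at its first $k$ faces. Let $\cJ_R(K)$ be the sum of $k^4$ over all free segments in $K$ of length $k\ge R$.

\begin{lemma}\label{l:dev}
\begin{enumerate}
\item[(a)] Let $\sigma$ be a probability measure on an interval of an axis of $\LL$, or on a square of $\LL$, contained in $B_{5r}$ and of side comparable to $r$. Assume its density relative to the uniform measure is bounded. There is a probability measure $\sigma^*$ on $O(A\log L)$ points of its support with
\[\mu\big(|\sigma(\tilde h)-\sigma^*(\tilde h)|\ge A/10\big)\le e^{-cA^2\log L}.\]
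\item[(b)] Fix a compactly supported Lipschitz function $f$ whose derivative has bounded variation. Let $\|f\|^2=\iint(f(x)-f(y))^2(x-y)^{-2}dxdy$ and $Y_f=\sum_j\big(f(\frac jr)-f(\frac{j-1}r)\big)\tilde h(j[u])$. Then $\mu(|Y_f|\ge A/10)\le\exp(-cA^2/\|f\|^2)$, with $c$ independent of $f$. The same holds with $v$ in place of $u$.
\item[(c)] For $1\le R\le(\log\log L)^2$, $\mu(\cJ_R(B_r)>Ce^{-cR}r^2)\le\exp(-r^{1/30})$.
\end{enumerate}
\end{lemma}

\section{The dynamics and its mixing time}\label{s:dyn}

The Glauber dynamics on a system adds or removes each cube at rate $1$ whenever the result is in $\Omega$. (The rate in \cite{LT1} is $1/2$.) Its generator is $\cL$ and its semigroup is $P_t$. The mixing time is the first time at which, for every initial condition, the law is within total variation distance $1/(2e)$ of the uniform measure.

\begin{theorem}\label{t:A}
For every system of size $N$, $\tmix\le C\Lambda N^2\log N$. Here $C$ is universal, $\Lambda=\log^4N$ for dominos, and $\Lambda=\log^6N$ for lozenges.
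\end{theorem}

\begin{theorem}\label{t:B}
Let $U$ be a non-empty bounded open set whose boundary is a rectifiable curve, and let $G'$ be the set of faces in $LU$. Assume that $|h_m-\p_0|$ is bounded uniformly in $L$, where $\p_0$ is a plane of fixed slope. Then, for large $L$, the dynamics on $\Omega_{m,G'}$ satisfies $cL^2\log L\le\tmix\le CL^2\log L$.
\end{theorem}

\subsection{Monotonicity}
Using the same clocks, evolutions with ordered initial conditions, boundary values, floors and ceilings stay ordered. Hence $P_t$ preserves increasing functions. By reversibility, the law started from $I_+$ has an increasing density \cite{PW}. By Harris' theorem \cite{Ha}, the law started from any deterministic configuration satisfies the FKG inequality.

We often use FKG as follows. Suppose that $O(A\log L)$ events, all increasing or all decreasing, have an intersection of probability at most $e^{-cA^2}$. Then one of them has probability at most $e^{-c'A/\log L}$, so its complement holds w.o.p. We call this \emph{the FKG trick}.

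A property that holds w.o.p.\ at each fixed time holds w.o.p.\ at all times up to $L^3$. Indeed, take a time grid of mesh $L^{-k}$ with $k$ large, so that two clocks are unlikely to ring in one cell.

A finite set $S$ of cubes is \emph{addable} to $I$ if it is disjoint from $I$ and $I\cup S$ is an ideal. It is \emph{removable} if $S\subset I$ and $I\setminus S$ is an ideal. For $S\subset\cP$ put
\[\partial_Sf(I)=1\{S\text{ removable}\}\,(f(I)-f(I\setminus S)),\qquad\cI(f)=\sum_{x\in\cP}\pi(\partial_xf).\]
For a tilted measure $\pi$,
\begin{equation}\label{e:drift}
-\pi(\cL f)=\sum_{x\in\cP}(1-e^{-\beta([x])})\,\pi(\partial_xf).
\end{equation}

\section{Towers and a covariance inequality}\label{s:tow}

\subsection{Weighted towers}
A \emph{column} of direction $\alpha$ is a maximal set of cubes that agree in the coordinates outside $\alpha$. It is a chain of covers, and it projects to a thread in the sense of \cite{LT1}. A \emph{tower} $S$ is a finite interval of a column. Let $e^-(S)$ and $e^+(S)$ be the edges of $G$ given by the covers of the column just below and just above $S$. A \emph{pair} consists of two disjoint directions.

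For the lozenge direction $\{3\}$, and for the domino pair $\{1,2\},\{3,4\}$, we use the planar coordinates
\[(s,z)=\big(n_3-\tfrac{n_1+n_2}2,\ n_1-n_2\big),\qquad(s,z)=(n_1+n_2-n_3-n_4,\ n_1-n_2-n_3+n_4),\]
respectively. An edge has the coordinates of its midpoint. The other cases follow by symmetry.

Edge weights $M\ge0$ are \emph{compatible} with $\beta$ if $M(e^+(y))=e^{\beta([y])}M(e^-(y))$ for all $y\in\cP$. For $\cA\subset\cP$, summing over towers of direction $\alpha$, define
\[Z_\alpha=\sum_{S\subset\cA}\Big(M(e^-(S))1\{S\text{ removable}\}-M(e^+(S))1\{S\text{ addable}\}\Big).\]
Compatibility gives
\begin{equation}\label{e:ibp}
\pi(fZ_\alpha)=\sum_{S\subset\cA}M(e^-(S))\,\pi(\partial_Sf).
\end{equation}
In particular, $Z_\alpha$ has mean zero conditionally on $I\setminus\cA$.

\begin{lemma}\label{l:inc}
Let $y\in\cA$ be addable to $I$. There are two edges $e',e''$, depending only on $y$ and $\alpha$, with
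\begin{equation}\label{e:inc}
Z_\alpha(I\cup y)-Z_\alpha(I)\ge M(e^+(y))+M(e^-(y))-M(e')-M(e'').
\end{equation}
One may add $\min(M(e'),M(e''))$ to the right side for each cube $x\notin\cA$, outside the column of $y$, that becomes addable or ceases to be removable when $y$ is added.

Relative to $y$, for lozenges $e^\pm(y)$ are at $(\pm\frac12,0)$ and $e',e''$ are at $(0,\pm1)$. For dominos they are at $(\pm\frac12,\frac12)$ and $(\pm\frac12,-\frac32)$ for one direction of the pair, and at the mirror images in $z$ for the other.
\end{lemma}

\begin{proof}
In the column of $y$, the tower $[y,y']$ is addable to $I$ if and only if $(y,y']$ is addable to $I\cup y$. The two have the same weight, and both or neither lie in $\cA$. Removable towers are matched in the same way. Only $\{y\}$ is unmatched, and it contributes the first two terms of \eqref{e:inc}.

A tower in another column matters in two cases. It contains an upper cover of $y$ and becomes addable, or it contains a lower cover and ceases to be removable. By symmetry take $y=0$ and $\alpha=\{3\}$ or $\{1,2\}$. The successor of $y$ in its column is absent and its predecessor is present. This leaves the following possibilities for the top cube in the first case and the bottom cube in the second.
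\[\begin{array}{l|ccc}
&\text{top}&\text{bottom}&\text{cube in between}\\\hline
\text{lozenges}&e_1&-e_2&e_1-e_2\\
&e_2&-e_1&e_2-e_1\\\hline
\text{dominos}&e_3&-e_1-e_4&e_3-e_1-e_4\\
&e_2+e_3&-e_4&e_2+e_3-e_4
\end{array}\]
An addable tower is determined by its top, and a removable tower by its bottom. In each row $e^+(\text{top})=e^-(\text{bottom})$ as edges of $G$; these are the edges $e',e''$. The cube in between must belong to $I$ in the first case and cannot belong to $I$ in the second. So each row accounts for at most one tower. A cube $x$ as in the statement is a tower that uses up a row without being counted in $Z_\alpha$.
\end{proof}

\begin{lemma}\label{l:tilt}
There are $\eps_0>0$ and tilts $\beta_\eps$, $0\le\eps\le\eps_0$, with $\beta_0=0$ and $c/N\le\partial_\eps\beta_\eps\le C/N$ on $\cP$, with the following property. For each pair there are compatible weights $c\le M\le C$ such that the right side of \eqref{e:inc}, summed over the pair, is at least $cN^{-2}$.
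\end{lemma}

\begin{proof}
Write $(\sigma,\theta)=(s,z)/N$, so that $|\sigma|,|\theta|\le1/2$. For lozenges take $\beta_\eps=\eps/N$ and Wilson's weight with an exponential factor, $M=e^{\eps\sigma}\cos\theta$. The right side of \eqref{e:inc} is $2e^{\eps\sigma}\cos\theta\,(\cosh\frac\eps{2N}-\cos\frac1N)\ge cN^{-2}$.

For dominos put
\[\Theta=\sqrt{\cosh^{-2}\theta+\eps^2\cosh^2\sigma},\qquad M_\pm=\Theta\pm\eps\sinh\sigma,\qquad b=\frac{\eps\cosh\sigma\cosh\theta}{\sqrt{1+\eps^2\cosh^2\sigma\cosh^2\theta}}.\]
Then $\partial_\sigma\log M_\pm=\pm b$. Take $\beta_\eps=b/N$. Since $b$ is even and symmetric in $\sigma,\theta$, the same tilt serves both pairs.

Along each thread define $M$ by compatibility, starting at $s=1/2$ from $M_+$ for $\{1,2\}$ and from $M_-$ for $\{3,4\}$. The edges of a thread have constant $z$, and its faces lie alternately at $z\pm\frac12$. All derivatives of $b$ are $O(\eps)$. The first-order errors due to the offsets $\pm\frac12$ form an alternating sum, so the midpoint rule gives $M=M_\pm+O(\eps N^{-2})$.

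In \eqref{e:inc} the terms $\pm\eps\sinh\sigma$ cancel. The sum over the pair is $N^{-2}(-4\partial_\theta^2\Theta+O(\eps)+o(1))$. Finally $\partial_\theta^2\Theta\le-1/4$ for small $\eps$.
\end{proof}

Write $\pi_\eps$ for the corresponding measure. In the rest of this section $\pi=\pi_\eps$.

If $S$ is removable from $I$ and $x\in S$, removing the part of $S$ above $x$ changes $\pi(I)$ by a bounded factor. For $x$ removable, let $c_x(I)$ count the towers $S\subset\cP$ through $x$ whose part up to $x$ is removable and whose part above $x$ is addable. By telescoping, for increasing $f$,
\begin{equation}\label{e:tel}
\sum_S\pi(\partial_Sf)\le C\sum_x\pi(c_x\partial_xf),\qquad\sum_{|S|\le R}\pi(\partial_Sf)\le CR^2\cI(f).
\end{equation}

\subsection{Long towers}

\begin{lemma}\label{l:count}
Let $S\subset\cP$ be a tower, and let $n_S$ be the number of dimers crossed by its projection. Then $\pi(S\text{ removable})\,\pi(2^{n_S})\le1$.
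\end{lemma}

\begin{proof}
If $S$ is removable, each of its cubes is on top of its face. So on the projection $h$ equals a fixed function $h_0$ that crosses no dimer. Let $\zeta$ be any possible restriction of $h$ to the projection, crossing $n$ dimers. Then $h_0-\zeta$ is non-decreasing along the path, with $n$ unit steps.

For each of the $2^n$ subsets of these steps, choose a non-decreasing $1$-Lipschitz map $\psi:\Z\to\Z$ with $\psi(0)=0$ such that $\psi(h_0-\zeta)$ increases exactly at the chosen steps. The map
\[(h,h')\mapsto(h'+\psi(h-h'),\ h-\psi(h-h'))\]
preserves $\Omega^2$, because each component is monotone, commutes with integer shifts, and lies between $h$ and $h'$. It also preserves $h+h'$, and hence the product weight. Theorem~\ref{t:hks} gives
\[\pi(S\text{ removable})\,\pi(\zeta)\le\pi\big(\zeta+\psi(h_0-\zeta)\big)\,\pi\big(h_0-\psi(h_0-\zeta)\big).\]
The two restrictions on the right determine $\zeta$ and the subset. Summing over all $\zeta$ and all subsets proves the lemma.
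\end{proof}

Call a tower $S\subset\cP$ \emph{likely} if $\pi(S\text{ removable})\ge N^{-20}$, and \emph{long} if $|S|\ge R_0=C_0\log N$. Two distinct directions are \emph{transverse}, unless they form a domino pair.

\begin{proposition}\label{p:long}
If $C_0$ is large, there is no long likely tower all of whose cubes belong to long likely towers transverse to it.
\end{proposition}

\begin{proof}
Let $q=\lceil100\log_2N\rceil$, $j=C_1q$ and $k=j+q+1$, with $C_1$ large and $C_0$ larger still. Suppose that such a tower exists, in direction $\alpha$. Pick five of its cubes spaced by $ku_\alpha$. The transverse tower through each of them extends far upwards or far downwards, in one of two directions. Two of the five cubes share both the direction and the side.

Each subtower of a likely tower is removable, and also addable, with probability at least $\delta=cN^{-20}$. We now apply symmetries, possibly reversing the order; below we use only $|\beta|\le C/N$. We obtain $k'\ge k$ and three towers in $\cP$,
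\[S=[y-k'u,\,y],\qquad S'=[y-kv,\,y],\qquad S''=[y_0,\,y-k'u],\qquad y_0=y-k'u-kv,\]
each removable with probability at least $\delta$. Here $y=0$, or $y\in\{0,-e_2\}$ for dominos.

If $S$ is removable from $I$ and $S'$ from $I'$, then both are removable from $I\cap I'$. By the four functions theorem, both are removable with probability at least $\delta^2$. By Lemma~\ref{l:count}, $\pi(n_{S''}\ge q)\le2^{-q}/\delta$. Hence with probability at least $\delta^2-2^{-q}/\delta$,
\begin{equation}\label{e:corner}
S\text{ and }S'\text{ are removable},\qquad y_0+q\one\notin I.
\end{equation}

Let $(a,b,\ell)=(n_1,n_2,n_3)$ for lozenges and $(a,b,\ell)=(n_1,n_3,n_4)$ for dominos; in the latter case $n_2=a+b-\ell-\chi$. Let $Q_q=\{-j\le a,b\le0,\ 0\le\ell<q\}$. All its cubes are above $y_0$, so it is disjoint from $I_-$. A cube outside $Q_q$ that covers a cube of $Q_q$ has $a=1$, $b=1$ or $\ell=q$. By the choice of $k$, it then lies above $\min S'$, above $\min S$ or above $y_0+q\one$, respectively, and it is not in $S\cup S'$. So on \eqref{e:corner} all these cubes are absent, while $y\in I$.

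Condition on any value of $I\setminus Q_q$ in which these cubes are absent. The possible values of $I\cap Q_q$ form a down-closed family of down-closed subsets of $Q_q$, and their weights are equal within a factor $2$. Let $\mathcal Z_q$ be the number of down-closed subsets of $Q_q$. Those containing $y$ contain the whole layer $\ell=0$, except possibly its top cube, so there are at most $2\mathcal Z_{q-1}$ of them. By FKG, the conditional probability of $y\in I$ is at most $4\mathcal Z_{q-1}/\mathcal Z_q$.

The sequence $\mathcal Z_q$ is log-concave. To see this, apply the four functions theorem to all down-closed subsets of $Q_{q+1}$ and to those that contain its first layer and avoid its last. Counting layer by layer, $\mathcal Z_q\le2^{Cjq}$. Some level set of $\sum_in_i$ is an antichain of size $cj^2$ in $Q_j$, so $\mathcal Z_j\ge2^{cj^2}$. Therefore
\[\mathcal Z_q/\mathcal Z_{q-1}\ge(\mathcal Z_j/\mathcal Z_q)^{1/(j-q)}\ge2^q\]
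for large $C_1$. We conclude that $\delta^2\le2^{-q}/\delta+4\cdot2^{-q}$, which is false.
\end{proof}

\subsection{The covariance inequality}
Let $Y$ count the removable cubes in a given finite subset of $I_-$. It is a decreasing function on $\Omega$, so $W=N^{-2}V-Y$ is increasing.

\begin{proposition}\label{p:cov}
For every increasing $f:\Omega\to[0,1]$,
\[\Cov_\pi(f,W)\le C\Lambda\,\cI(f)+N^{-15}.\]
\end{proposition}

\begin{proof}
\emph{One stage.} Fix $\cA\subset\cP$ and a pair. Let $Z$ be the sum of the two $Z_\alpha$, with the weights of Lemma~\ref{l:tilt}, and put
\[Z'=\sum_{x\in\cP\setminus\cA}\big(1\{x\text{ removable}\}-e^{\beta([x])}1\{x\text{ addable}\}\big).\]
Adding $y\in\cA$ lowers $Z'+Y$ by at most $2$ for each cube $x\notin\cA$ that becomes addable or ceases to be removable. Such an $x$ equals $y\pm e_i$. Since the two directions are disjoint, $x$ is outside the column of $y$ for at least one of them. Lemmas~\ref{l:inc} and~\ref{l:tilt} thus show that $CZ+Z'-W$ increases when a cube of $\cA$ is added.

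Let $f_\cA=\pi(f\mid I\setminus\cA)$, which is increasing. FKG conditionally on $I\setminus\cA$ gives
\[\pi\big((f-f_\cA)(CZ+Z'-W)\big)\ge0.\]
We have $\pi(fZ')\le\cI(f)$ and $\pi(f_\cA Z')=\cI(f_\cA)$. Together with \eqref{e:ibp}, this yields
\begin{equation}\label{e:stage}
\cI(f_\cA)+\pi((f-f_\cA)W)\le\cI(f)+C\sum_{S\subset\cA}\pi(\partial_Sf).
\end{equation}
The sum is over towers in the two directions of the pair. Both terms on the left are non-negative.

\emph{Choice of the stages.} Let $\mathcal U_\alpha$ be the union of the long likely towers of direction $\alpha$. For dominos take
\[\cA_1=\mathcal U_{\{1,2\}}\cup\mathcal U_{\{3,4\}},\qquad\cA_2=\cP,\]
with the pairs $(\{2,3\},\{4,1\})$ and $(\{1,2\},\{3,4\})$, in this order. For lozenges take
\[\cA_1=\mathcal U_{\{1\}},\qquad\cA_2=\mathcal U_{\{1\}}\cup\mathcal U_{\{2\}},\qquad\cA_3=\cP,\]
with the pairs $(\{2\},\{3\})$, $(\{1\},\{3\})$ and $(\{1\},\{2\})$.

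Put $\cA_0=\emptyset$ and $f_k=f_{\cA_k}$. Apply \eqref{e:stage} to $f_{k-1}$ and $\cA_k$. Towers contained in $\cA_{k-1}$ contribute nothing. No other tower in the sum is both long and likely, either by the definition of $\cA_{k-1}$ or by Proposition~\ref{p:long}. There are $O(N^4)$ towers, so by \eqref{e:tel},
\[\cI(f_k)+\pi((f_{k-1}-f_k)W)\le CR_0^2\,\cI(f_{k-1})+CN^{-16}.\]
Iterate over the two or three stages, and use $\Cov(f,W)=\sum_k\pi((f_{k-1}-f_k)W)$.
\end{proof}

\section{Proof of Theorem \ref{t:A}}\label{s:gen}

We first reach the tilted measure by lowering a floor, in the manner of a strong stationary dual \cite{DF}. Then we remove the tilt.

We need a standard bound on corner growth. Remove each maximal element of $\cP$ at rate $1$ until nothing is left. The time $\tau$ this takes is a maximum, over at most $C|\cP|3^D$ chains, of sums of at most $D$ independent exponential variables. Hence
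\begin{equation}\label{e:lpp}
\mathbb P(\tau>t)\le C|\cP|\,6^De^{-t/2}.
\end{equation}

\begin{proposition}\label{p:floor}
Let $0<\eps\le\eps_0$ and $T=C\Lambda(D+\log N)N/\eps$. Then $P_Tf(I_+)\le\pi_\eps(f)+N^{-10}$ for every increasing $f:\Omega\to[0,1]$.
\end{proposition}

\begin{proof}
Start from $F_0=I_+$ and remove each maximal cube of $F_t\setminus I_-$ at rate $\gamma=c_1\eps/(\Lambda N)$, with $c_1$ small. Let $\pi_F$ be $\pi_\eps$ conditioned on $I\supset F$. Put $f_t=P_{T-t}f$ and $y(t)=\mathbb E\,\pi_{F_t}(f_t)$.

For a maximal cube $x$ of $F\setminus I_-$, let $Y_x=1\{x\text{ removable}\}$. The configurations in the support of $\pi_{F\setminus x}$ that miss $x$ are obtained by removing $x$ from those of $\pi_F$. Hence
\[\pi_F(f_t)-\pi_{F\setminus x}(f_t)=\frac{-\Cov_{\pi_F}(f_t,Y_x)+\pi_F(\partial_xf_t)}{e^{\beta([x])}+\pi_F(Y_x)}.\]
Both terms of the numerator are non-negative. Let $\cI_F$ be the quantity $\cI$ for the system $\{F\subset I\subset I_+\}$. Proposition~\ref{p:cov} in that system gives
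\[\sum_x\big(\pi_F(f_t)-\pi_{F\setminus x}(f_t)\big)\le C\Lambda\cI_F(f_t)+N^{-15}+\sum_x\pi_F(\partial_xf_t).\]
On the other hand, as in \eqref{e:drift},
\[-\pi_F(\cL f_t)\ge\frac{c\eps}N\cI_F(f_t)+\sum_x\pi_F(\partial_xf_t).\]
It follows that $y'\ge-\gamma N^{-15}$. By \eqref{e:lpp}, $F_T=I_-$ except with probability $N^{-11}$. Since $y(0)=P_Tf(I_+)$, the proposition follows.
\end{proof}

Now let $\eps(t)=\eps_0\exp(-t/(C_1\Lambda N^2))$ and $y(t)=\pi_{\eps(t)}(f_t)$, where $f_t=P_{T'-t}f$. By FKG and Proposition~\ref{p:cov},
\[\partial_\eps\pi_\eps(f_t)\le\frac CN\Cov(f_t,V)\le CN\big(\Lambda\cI(f_t)+N^{-15}\big).\]
By \eqref{e:drift}, $-\pi_\eps(\cL f_t)\ge c\eps\,\cI(f_t)/N$. So for large $C_1$ we get $y'\ge-CN^{-14}|\eps'|$.

Choose $T'=O(\Lambda N^2\log N)$ with $\eps(T')=N^{-12}$. Then $\pi_{\eps(T')}$ is within $O(N^{-10})$ of $\pi_0$. Combined with Proposition~\ref{p:floor} for $\eps=\eps_0$, this gives
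\[P_{T+T'}f(I_+)\le\pi_0(f)+CN^{-10}.\]
Reversing the order gives the matching lower bound from $I_-$. Apply both to $f=1\{x\in I\}$ and sum over $x\in\cP$. The extremal evolutions, and hence all evolutions, have coalesced at time $T+T'$, except with probability $O(N^{-7})$. \qed

\section{Proof of Theorem \ref{t:B}}\label{s:pl}

We center $G'$ at an interior point of $LU$.

\subsection{The upper bound}

\subsubsection{Truncating towers at a fixed length}
The next estimate loses no logarithm. Here $\cJ_R$ is computed in a set of faces of diameter $O(N)$ containing the projection of $\cP$.

\begin{proposition}\label{p:trunc}
Let $R\ge1$, $\gamma>0$, $\eps\le\eps_0$ and $\eps(t)=\eps\exp(-t/(C_1R^2N^2))$, with $C_1$ large. For increasing $f\ge0$ and every $T$,
\[\pi_\eps\big((P_Tf)^2\big)\le e^{C\gamma\eps^2N^2}\Big(\pi_{\eps(T)}(f^2)+CN^7\|f\|_\infty^2\sup_{\eps'\le\eps}\pi_{\eps'}(\cJ_R>\gamma N^2)\Big).\]
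\end{proposition}

\begin{proof}
Lemma~\ref{l:tilt} with $\cA=\cP$, FKG and \eqref{e:tel} give, for increasing $\phi$,
\[\partial_\eps\pi_\eps(\phi)\le CN\sum_x\pi_\eps(c_x\partial_x\phi).\]
Addable and removable towers cross no dimers. So if $c_x$ is large, a free segment of length at least $c\sqrt{c_x}$ ends near $x$. Therefore $\sum_xc_x^21\{c_x>CR^2\}\le C\cJ_R$.

Let $f_t=P_{T-t}f$ and $y(t)=\pi_{\eps(t)}(f_t^2)$. We have $\partial_tf_t^2\ge-\cL(f_t^2)+\sum_x(\partial_xf_t)^2$. For large $C_1$, the drift \eqref{e:drift} of $f_t^2$ absorbs the terms with $c_x\le CR^2$. For the other terms use $\partial_x(f_t^2)\le2f_t\partial_xf_t$. We get
\[y'\ge\sum_x\pi_{\eps(t)}\Big((\partial_xf_t)^2-C|\eps'|N\,c_x1\{c_x>CR^2\}f_t\,\partial_xf_t\Big)\ge-C(\eps'N)^2\,\pi_{\eps(t)}(f_t^2\cJ_R).\]
Since $\int(\eps'N)^2dt\le C\eps^2$ and $\cJ_R\le CN^7$, Gronwall's lemma concludes the proof.
\end{proof}

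\subsubsection{Erosion of a cap}
Let $A=\log^5L$.

\begin{lemma}\label{l:erode}
There are a flat $\xi$, a face $x_*\in B_{c_0r/2}$ and a time $T\le Cr^2$ with the following property. The dynamics on $\Omega^\xi$, started from the lowest element of $F=F(A,B_{c_0r})$, satisfies $\tilde h_T(x_*)\le A/4$ w.o.p.
\end{lemma}

\begin{proof}
Let $f$ be the trapezoid rising from $0$ to $1$ on $[0,c_0/3]$ and falling on $[2,2+c_0/3]$. Then $Y_f=\sigma(\tilde h)-\sigma'(\tilde h)$ for probability measures $\sigma$ in $B_{c_0r/2}$ and $\sigma'$ outside $B_r$. Let $E$ be the event that $\tilde h\ge A/4$ on the support of $\sigma^*$.

By Lemma~\ref{l:dev}(a,b), the event that $E$ holds and $\sigma'(\tilde h)\le H$ has $\mu$-probability at most $e^{-c_1A^2}$. By Lemmas~\ref{l:dev}(c) and~\ref{l:box}(a), for any constant $R$ we can choose a flat $\xi$ with
\[\pi^\xi(E)\le8e^{-c_1A^2},\qquad\pi^\xi(\cJ_R>\gamma N^2)\le8e^{-r^{1/30}},\qquad\gamma=Ce^{-cR}.\]
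Here $N\asymp r$ is the size of $\Omega^\xi$.

By Lemma~\ref{l:box}(b), $\pi_\eps(F)\ge1/2$ for $\eps=CA/r$. Because of the floor and ceiling, $\pi_{\eps'}\le e^{C\eps'rA}\pi^\xi$ for all $\eps'$. Choose $R$ so that $C\gamma\eps^2N^2\le c_1A^2/4$. Then choose $T=Cr^2$ so that $\pi_{\eps(T)}(E)\le e^{-c_1A^2/2}$. Proposition~\ref{p:trunc} gives
\[\tfrac12\big(P_T1_E(\min F)\big)^2\le\pi_\eps\big((P_T1_E)^2\big)\le2e^{-c_1A^2/4}.\]
The FKG trick provides $x_*$.
\end{proof}

\subsubsection{Mean curvature iteration}
For a large constant $K$ define
\[u_n(x)=\p_0(x)+a_n\Big(1-\frac{|x|^2}{K^2L^2}\Big),\qquad a_0=CL,\qquad a_{n+1}=a_n-A/2,\]
and stop when $a_n<7A$. We take $a_0$ so that $u_0$ is above the maximal configuration, and then $K$ so that all slopes of $u_n$ on $G'$ are close to that of $\p_0$. Let $r_n=C_2KL\sqrt{A/a_n}$, $t_0=0$ and $t_{n+1}=t_n+Cr_n^2$, with $C$ as in Lemma~\ref{l:erode}.

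Let $\mathcal G_n$ be the event that the maximal evolution is below $u_n$ on $G'$ throughout $[t_n,L^3]$. We claim that w.o.p.\ $\mathcal G_n$ implies $\mathcal G_{n+1}$.

Fix $x\in G'$ and $t\in[t_{n+1},L^3]$. Let $\mathfrak q$ be the tangent plane of $u_n$ at $x$. Take the system of Lemma~\ref{l:erode} with $r=r_n$ and $\p=\mathfrak q-A$, translated so that $x_*$ is at $x$ or adjacent to it. Run it during $[t-T,t]$ with the same clocks.

On $\mathcal G_n$ the true height is below $\p+A$ during this interval. It is below $\p-A$ at the frozen faces adjacent to $G'$, since $a_n\ge7A$. For large $C_2$ it is also below $\p-A$ outside the translated box $B_{c_0r}$. The auxiliary evolution starts above $\p+A$ in that box and never goes below $\p-3H$. So it dominates the true evolution there. Hence w.o.p., on $\mathcal G_n$,
\[h_t(x)\le u_n(x)-A/2\le u_{n+1}(x),\]
which proves the claim.

The total time is $T_1\le CL^2\sum_nA/a_n\le CL^2\log L$. The minimal evolution is treated symmetrically. So w.o.p.\ all evolutions satisfy $|h-\p_0|\le7A$ throughout $[T_1,L^3]$.

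During that interval they agree with the dynamics on
\[\Omega'=\{h\in\Omega_{m,G'}:|h-\p_0|\le\log^6L\}.\]
By Lemma~\ref{l:flat}, $\Omega'$ has equilibrium probability $1-o(1)$. It remains to show that the dynamics on $\Omega'$ is within $o(1)$ of equilibrium after time $O(L^2(\log\log L)^6)$.

From now on $\pi$ is uniform on $\Omega'$. Along a chain, $p\cdot n$ increases by at least $\min_ip_i$ at each step. So the depth is at most $D=C\log^6L$.

\subsubsection{The extremal evolutions in $\Omega'$}
Put $R=(\log\log L)^2$ and $\gamma=Ce^{-cR}$. We first show that
\begin{equation}\label{e:J}
\pi(\cJ_R(G')>\gamma L^2)\le\exp(-L^{1/100}).
\end{equation}
Let $r=\sqrt L$, and consider a translate of $B_r$ inside $G'$. Take box systems with $\p=\p_0-\log^6L-2H$ and $A=3\log^6L$. Let $E$ be an event on the dimers in $B_{c_0r}$, and let $F=F(A,B_{c_0r})$.

If $h\in\Omega'\cap E$ and $h'\in\Omega^\xi\cap F$, then $h\wedge h'$ has the boundary values of $h'$ and lies in $\Omega^\xi\cap E$. Also $h\vee h'$ has the boundary values of $h$. The four functions theorem and Lemma~\ref{l:box} give, for a suitable $\xi$,
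\[\pi(E)\le2\pi^\xi(E)/\pi^\xi(F)\le e^{CA^2}\mu(E).\]
Cover $G'$ by overlapping translates of $B_{c_0r}$ and apply Lemma~\ref{l:dev}(c). Free segments in $\Omega'$ have length $O(D)$. The $O(L^{3/2})$ faces left uncovered near the boundary therefore contribute $O(L^{3/2}D^5)$. This proves \eqref{e:J}.

Apply Proposition~\ref{p:floor} with $\eps=\Lambda D/N$, which takes time $O(L^2)$. Then apply Proposition~\ref{p:trunc} with $T=R^3N^2$. We have $\pi_{\eps'}\le e^{C\eps'LD}\pi$, and both $\gamma\eps^2N^2$ and $\eps(T)LD$ are at most $e^{-c'R}$. For an increasing event $E$, take $f=e^{c'R/2}+1_E$ and expand the squares. Using \eqref{e:J}, we obtain
\[\pi_\eps(P_T1_E)\le\pi(E)+Ce^{-c'R/2}.\]
The same argument applies from below. Since the extremal laws are stochastically monotone in time, for all $t\ge T_2=CR^3L^2$ and all cubes $x$,
\begin{equation}\label{e:close}
\mathbb P(\text{the two extremal evolutions differ at $x$ at time }t)\le Ce^{-cR}.
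\end{equation}
This is smaller than any power of $1/D$. It is not small enough for a union bound over cubes, so general initial conditions need a further argument.

\subsubsection{General initial conditions}
Let $\cE(\phi)=-\pi(\phi\cL\phi)$. The \emph{wall} $\mathcal W_j$ is the set of cubes of $\cP$ with $z=j$. It has $O(LD)$ cubes, and it separates its two sides. For dyadic $r\ge4D$, let $\Pi_r$ be the conditional expectation given the walls with $j\in2r\Z$. Let $\Pi_r'$ be the one given the walls with $j\in r+2r\Z$, and let $K_r=\Pi_r\Pi_r'$.

\begin{lemma}\label{l:strip}
\begin{enumerate}
\item[(a)] Conditionally on the outside of a strip of width $r$ in $z$, the dynamics in the strip has spectral gap at least $c/(rD)^2$.
\item[(b)] If $I,I'$ differ at $k$ cubes of the walls with $j\in2r\Z$, then $K_r(I,\cdot)\le e^{kD^C/r}K_r(I',\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be $Z_{\{3\}}$ for lozenges and $Z_{\{1,2\}}+Z_{\{3,4\}}$ for dominos. Take $\beta=0$, let $\cA$ be a strip, and let $M=w(z)$ with $w\ge0$ concave. By Lemma~\ref{l:inc}, $Z$ increases when a cube of $\mathcal W_j\cap\cA$ is added. The increase is at least
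\[2w(j)-w(j+1)-w(j-1)\quad\text{or}\quad2\big(w(j+\tfrac12)+w(j-\tfrac12)-w(j+\tfrac32)-w(j-\tfrac32)\big),\]
for lozenges and dominos respectively.

(a) With a parabola $w\le Cr^2$, FKG and \eqref{e:tel} give $\Cov(f,V)\le Cr^2D^2\cI(f)$ for increasing $f$. The gap $\lambda$ of a monotone reversible chain has a non-constant increasing eigenfunction $f$. It satisfies $\lambda\Cov(f,V)=\cI(f)>0$, which proves (a).

(b) Fix values $\xi$ on $\mathcal W_{-r}\cup\mathcal W_r$, and let $\xi'$ have one more cube, say on $\mathcal W_r$. Let $\mathcal Z(\xi,\zeta)$ count the configurations in the strip with value $\zeta$ on $\mathcal W_0$. It is positive for all $\xi,\zeta$, since $r>D$. It suffices to show that $\phi(\zeta)=\log(\mathcal Z(\xi',\zeta)/\mathcal Z(\xi,\zeta))$ has oscillation at most $D^C/r$.

Fix $\zeta$, and couple the two conditional measures monotonically. For $0<j\le D+1$, take $\cA=\{0<z<r\}$ and
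\[w(z)=r^{-1}\min\{(z+2)(r+2-j),\ (j+2)(r+2-z)\}.\]
The mean of $Z$ is zero under both measures. Each discrepancy on $\mathcal W_j$ raises $Z$ by at least $c$. The extra cube of $\xi'$ affects a bounded number of towers, and lowers $Z$ by at most $CD/r$. Hence the expected number of discrepancies with $|z|\le D+1$ is at most $CD^2/r$.

Let $x\in\mathcal W_0$ be a cube that can be added to $\zeta$. Deleting all cubes $\ge x$ maps the configurations with wall $\zeta\cup x$ to those with wall $\zeta$. The deleted cubes lie in two columns through $x$. Indeed, taking $x=0$, the wall cubes $e_3$ and $e_1+e_2$ are absent for lozenges, and $e_1+e_2$ and $e_3+e_4$ are absent for dominos. So the number $\Upsilon_x$ of preimages is at most $D^2$, and it depends only on the cubes within distance $D+1$ of $x$. We have
\[\frac{\mathcal Z(\xi,\zeta\cup x)}{\mathcal Z(\xi,\zeta)}=\pi(\Upsilon_x\mid\xi,\zeta).\]
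This ratio is at least $D^{-2}$, by the same argument with the order reversed. Thus $|\phi(\zeta\cup x)-\phi(\zeta)|$ is at most $D^4$ times the probability of a discrepancy near $x$. Summing over $x$ gives
\[\sum_x|\phi(\zeta\cup x)-\phi(\zeta)|\le D^C/r.\]
The wall is an order-convex subset of a copy of $\Z^2$. Add its available cubes at rate $1$, starting from $\zeta$. As in \eqref{e:lpp}, the full wall is reached in expected time $O(D)$. Dynkin's formula now bounds the oscillation of $\phi$.
\end{proof}

\begin{lemma}\label{l:ent}
For every probability density $g$ and dyadic $r$ with $4D\le r\le L$,
\[\Ent(g)\le D^CLr\,\cE(\sqrt g)+D^C(L/r)^2.\]
\end{lemma}

\begin{proof}
Apply to $g$ successively $\Pi'_\rho$ and $\Pi_\rho$, for all dyadic $\rho$ from about $4D$ up to $r$. By Lemma~\ref{l:strip}(b), the logarithm of the final density has oscillation at most $D^C(L/r)^2$. This bounds its entropy.

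Consider one step, at scale $\rho$, applied to the current density $g'$. The strips $B$ are conditionally independent, so the entropy drops by at most $\sum_B\pi(\Ent_Bg')$. Here the subscript denotes conditioning on the outside of $B$. We use the elementary inequality
\[\Ent_Bg'\le C\Big(1+\log\frac{\max_Bg'}{\pi_B(g')}\Big)\Var_B\sqrt{g'}.\]
The logarithm is at most $D^CL/\rho$. At the first scale this holds because $B$ has $O(LD^2)$ cubes. At later scales it follows from Lemma~\ref{l:strip}(b) at scale $\rho/2$. Indeed, one further projection bounds the oscillation in a strip by the previous oscillation in a strip wider by $4\rho$.

Let $B^+$ be $B$ widened by $10\rho$ on each side, and let $g^*=\pi_{B^+}(g)$. The image of $g^*$ under the preceding projections does not depend on the cubes of $B$. Projections contract the Hellinger distance. By Lemma~\ref{l:strip}(a),
\[\pi(\Var_B\sqrt{g'})\le\pi\big((\sqrt g-\sqrt{g^*})^2\big)\le2\pi(\Var_{B^+}\sqrt g)\le C\rho^2D^2\sum_{x\in B^+}\pi\big((\partial_x\sqrt g)^2\big).\]
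Summing over $B$ and over the scales proves the lemma.
\end{proof}

Let $g_t$ be the density at time $t$ from any initial condition in $\Omega'$. We have $\frac d{dt}\Ent(g_t)\le-4\cE(\sqrt{g_t})$. Lemma~\ref{l:ent}, with $r\asymp L/D^{C+1}$, gives $\Ent(g_{L^2})\le D^{C'}$. So there is $t\in[T_2,T_2+L^2]$ with $\cE(\sqrt{g_t})\le D^{C'}/L^2$.

Now take $r\asymp L/D^{C'+2}$. By Lemma~\ref{l:strip}(a) and tensorization,
\[\|g_t-\Pi_rg_t\|_1+\|g_t-\Pi'_rg_t\|_1\le CrD\,\cE(\sqrt{g_t})^{1/2}=o(1).\]
Thus the law $\mu_t=g_t\pi$ is within $o(1)$ of $\mu_tK_r$. Couple the evolution with a stationary one. By \eqref{e:close} and Lemma~\ref{l:strip}(b),
\[\|\mu_tK_r-\pi\|\le D^C(L/r)^2e^{-cR}=o(1).\]
This completes the proof of the upper bound.

\subsection{The lower bound}
Here $\pi$ is uniform on $\Omega_{m,G'}$. Take $r=cL$ with $B_{4r}\subset G'$, and let $\p=\p_0-4H$. By Lemma~\ref{l:flat}, $\tilde h\ge H+1$ on $G'$ w.o.p.\ under $\pi$. The same holds under any law dominating $\pi$, and at all times up to $L^3$ for the dynamics started from such a law. So these configurations lie above the boundary values and floors of all box systems used below. Let $L^{1/10}\le A\le L^{1/6}$.

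\begin{lemma}\label{l:spread}
There is $\delta'\in(0,1)$ such that $F(A/9,B_{(1+\delta')r})$ holds w.o.p.\ under $\pi(\cdot\mid F(A,B_r))$.
\end{lemma}

\begin{proof}
Let $f(x)=\min\{1,\log_+(c_0/|x|)/\log(1/\delta)\}$. Its radial extension to the plane has Dirichlet energy $2\pi/\log(1/\delta)$, so $\|f\|^2\le C/\log(1/\delta)$. We have $Y_f=\sigma_-(\tilde h)-\sigma_+(\tilde h)$. Here $\sigma_-$ is supported in the segment $J=[-c_0r,0]$ of the first axis, and $\sigma_+$ in $[\delta c_0r,c_0r+1]$.

Let $E$ be the event that $\tilde h\le A/2$ on the support of $\sigma_+^*$. By Lemmas~\ref{l:dev} and~\ref{l:box}, some flat $\xi$ satisfies
\[\pi^\xi(E\mid F(A,J))\le\exp\big(CA^2-cA^2\log(1/\delta)\big)\le e^{-A^2}\]
if $\delta$ is small. The FKG trick gives a point $x_*\in[\delta c_0r,c_0r+1]$ with $\tilde h(x_*)>A/2$ w.o.p.\ under $\pi^\xi(\cdot\mid F(A,J))$.

Translate this box system in all ways that keep $J$ inside $B_r$, and use monotonicity. Do the same with the mirror image of the argument. We obtain $F(A/3,K)$ w.o.p., where $K$ is $B_r$ lengthened by $\delta'r=\delta c_0r/2$ at both ends of the first axis. Conditioned on this event, the measure dominates $\pi(\cdot\mid F(A/3,K))$. Repeating the argument along the second axis proves the lemma.
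\end{proof}

\begin{lemma}\label{l:persist}
There is $T\asymp L^2$ such that, if the initial law dominates $\pi$ and $F(A,B_{(1+\delta')r})$ holds initially w.o.p., then $F(A/10,B_r)$ holds w.o.p.\ at time $T$. The same is true with $A/9$ in place of $A$.
\end{lemma}

\begin{proof}
Use box systems of radius $\rho=\delta'r/3$ and amplitude $A'=A/4$, and let $F=F(A',B_{c_0\rho})$. Let $\sigma$ be uniform on $\LL\cap B_{c_0\rho}$. Let $E$ be the event that $\tilde h\le A'/2$ on the support of $\sigma^*$. Choose a flat $\xi$ for which the error event in Lemma~\ref{l:dev}(a) has $\pi^\xi$-probability at most $4e^{-cA^2\log L}$.

Let $E'=\{\sigma(\tilde h)\le0.6A'\}$. We use Davies' method \cite{Da} with $\phi=\theta\sigma(h)$. A flip changes $\phi$ by $O(\theta/\rho^2)$, and there are $O(\rho^2)$ possible flips. So the symmetric part of $e^\phi\cL e^{-\phi}$ is at most $C\theta^2/\rho^2$. For $T=\tau\rho^2$ and $\theta=cA/\tau$,
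\[\pi^\xi(1_FP_T1_{E'})\le\exp(-0.4\,\theta A'+C\theta^2\tau)\le e^{-c'A^2/\tau}.\]
Since $\pi^\xi(F)\ge e^{-CA^2}$, for small $\tau$ the maximal evolution in $\Omega^\xi$ satisfies $\mathbb P(h_T\in E)\le e^{-A^2}$. By the FKG trick, $\tilde h_T(x_*)>A'/2$ w.o.p.\ at some face $x_*$.

Translate the box so that $x_*$ is at or next to any given face of $B_r$. The true evolution starts above the ceiling $\p+3A'$ of the box system, so w.o.p.\ it dominates the auxiliary one. The argument for $A/9$ is identical.
\end{proof}

Let $\mu_t$ be the law of the maximal evolution. Its density is increasing. By FKG, $\mu_t(\cdot\mid F)$ dominates $\pi(\cdot\mid F)$ for $F=F(A,B_r)$. The two lemmas give
\[\mu_{t+T}(F(A/90,B_r))\ge\mu_t(F(A,B_r))-O(L^{-1}).\]
The maximal configuration belongs to $F(L^{1/6},B_r)$. Indeed, the slope of $\p_0$ is interior, so the minimum of four nearby planes gives a pyramid of height $cL$ over $B_r$ that is below $h_m$ outside $G'$.

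After $c\log L$ iterations, at a time of order $L^2\log L$, the event $F(L^{1/10},B_r)$ still has probability $1-o(1)$. Its equilibrium probability is $o(1)$ by Lemma~\ref{l:flat}. This proves the lower bound. \qed

\appendix
\section{Equilibrium fluctuations}

\subsection{Measures with a parabolic profile}
The zigzag paths of $G$ form $d$ families. The paths of family $i$ are the level lines of $z_i=n_i-n_{i+1}$ (indices mod $d$), labelled by $k\in\Z+\frac12$. The edge $(n,n+e_i)$ is the crossing of path $z_i+\frac12$ of family $i$ with path $z_{i-1}-\frac12$ of family $i-1$.

Give the paths of family $i$ angles $\phi_i(k)$, periodic in $k$ and close to $p_1+\dots+p_i$. Angles are measured in full turns, with $\phi_0=\phi_d-1$. For an edge $e$ of type $i$, let $p_e=\phi_i-\phi_{i-1}$, evaluated on its two paths.

We use the following result of Kenyon \cite{Ke} and de Tili\`ere \cite{dT}. For the edge weights $\sin\pi p_e$ there is a determinantal Gibbs measure $\nu$ with $\nu(1_e)=p_e$. Its kernel $\mathsf K$ satisfies
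\begin{equation}\label{e:ker}
|\mathsf K(e,e')|\le C/(1+\operatorname{dist}(e,e')).
\end{equation}

Two comments are needed, since we allow $p_e\ge1/2$ and need uniform constants. First, Kenyon's formula writes the inverse Kasteleyn matrix $K^{-1}(b,w)$ as an integral of $\prod(\zeta-e^{2\pi\mathrm i\phi})^{\pm1}$ along a ray from $0$ to $\infty$. The product is over the paths separating $b$ from $w$. This identity is analytic in the angles, so it holds for all cyclically ordered angles; see also \cite{BCdT}. By periodicity, a decaying inverse is the one used in \cite{KOS} to construct the Gibbs measure.

Second, the integrand has two more poles than zeros, and they lie on disjoint arcs. On the ray bisecting the arc of zeros it is at most
\[C(1+|\zeta|)^{-2}\exp\big(-c|b-w|\min(|\zeta|,|\zeta|^{-1})\big).\]
This gives \eqref{e:ker} with a constant depending only on $\min_ep_e$.

Let $|a_e|\le1$ be supported in a box of side at most $L^3$. The inequality $|\det(1+X)|\le\exp(\operatorname{Re}\operatorname{tr}X+\frac12\|X\|_{\rm HS}^2)$, applied to $X=(e^a-1)\mathsf K$, gives with \eqref{e:ker}
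\begin{equation}\label{e:lap}
\log\nu\Big(\exp\sum_ea_e(1_e-p_e)\Big)\le C\log L\sum_ea_e^2.
\end{equation}
A centered height difference has this form, with $a$ any unit flow between the two faces. Within a square there is such a flow with $|a_e|\le1$ and $\sum a_e^2\le C\log L$. So w.o.p.\ all height differences in $B_{5r}$ are within $H/2$ of their means.

\begin{proof}[Proof of Lemma \ref{l:flat}]
For constant angles, $\nu=\mu$, which gives the first assertion. For the second, take $\mu$ centered at $\p+H$. W.o.p.\ it is above $h_m$ on the faces adjacent to $G'$ and below $\p+2H$ on $G'$. Conclude by the Gibbs property and monotonicity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:box}]
(a) By Markov's inequality, there is a flat $\xi$ such that the conditional mean of $\phi$, given $h=\xi$ outside $B_r$, is at most $2\mu(\phi)$. By Lemma~\ref{l:flat}, $\Omega^\xi$ has conditional probability at least $1/2$.

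(b) Put $c_i=(\cot\pi p_i+\cot\pi p_{i+1})^{-1}>0$. Add $2\kappa c_ik$ to $\phi_i(k)$ for $|k|\le Cr$, and extend periodically. Summing the edge probabilities, the mean height on $B_{5r}$ is $\bar h_p-\kappa Q$ up to a constant, where $Q=\sum_ic_iz_i^2$. Choose $c_1,c_0$ such that $Q\ge c_1r^2$ outside $B_r$ and $Q\le c_1r^2/3$ on $B_{c_0r}$. Take $\kappa=3A/(c_1r^2)$.

On the edges of faces in $B_r$, replace $\log\sin\pi p_e$ by its linearization at $p_i$. This multiplies $\nu$ by $\exp\sum a_e1_e$ with $a_e=O(A^2/r^2)$. By \eqref{e:lap} and Cauchy--Schwarz, the new measure satisfies $\nu'(E)\le2\nu(E)^{1/2}$ for every event $E$. So we may normalize heights so that w.o.p.
\[|h-(\p+3A-\kappa Q-2H)|\le H\quad\text{on }B_{5r}.\]

In $B_r$, the measure $\nu'$ is a tilted measure. Its tilt at a face is the alternating sum of the log-weights around that face. The constant terms cancel by the choice of $p$, and each corner of the face contributes $2\pi\kappa(\frac12\pm z_i)$. For lozenges the sum is $6\pi\kappa$. For dominos, $z_1-z_2+z_3-z_4=2\chi$, and the sum is $4\pi\kappa$ or $0$.

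W.o.p.\ under $\nu'$, the height is below $\xi$ on the faces adjacent to $B_r$, below $\p+3A$ in $B_r$, and in $F$. Monotonicity proves the first assertion. On $\Omega^\xi$, the measure with tilt $CA/r^2$ has density at most $e^{C'A^2}$ with respect to $\pi^\xi$. This proves the second.
\end{proof}

\subsection{Proof of Lemma \ref{l:dev}}
(a) Let $n=A\log L$. Cover the support of $\sigma$ by $O(n)$ disjoint squares of mass at most $1/n$. Define $\sigma^*$ by moving the mass of each square to one of its points. Use unit flows inside the squares. Then $\sigma(\tilde h)-\sigma^*(\tilde h)=\sum a_e(1_e-p_e)$ with $|a_e|\le C/n$ and $\sum a_e^2\le C\log L/n$. Applying \eqref{e:lap} to $\pm cna$ bounds the probability by $2\exp(-cnA/10+Cn\log^2L)$, as required.

For (b) and (c), recall that along a line of direction $\alpha$ the variables $\eta_\alpha$ form under $\mu$ the discrete sine process, of density $\varrho=\sum_{i\in\alpha}p_i$. Indeed, write the characteristic polynomial of \cite{KOS} as $P_0(\zeta)+wP_1(\zeta)$, with $\zeta$ dual to the line. The kernel of $\eta_\alpha$ then has symbol $1\{|P_0|>|P_1|\}$ or its complement, which is the indicator of an arc.

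(b) Summation by parts gives $Y_f=\sum_jf(j/r)(\eta_j-\varrho)$. Let $\omega=r^{-1/2}$. Convolve $f(\cdot/r)$ with an even kernel on $\Z$ whose Fourier transform is a smooth cutoff to $[-\omega,\omega]$, and call the result $a$. The second difference of $f(\cdot/r)$ has $\ell^1$ norm $O(1/r)$. So replacing $f(\cdot/r)$ by $a$ changes $Y_f$ by $O(\omega^{-2}/r)=O(1)$.

The sine process is the limit as $n\to\infty$ of $m=\lfloor\varrho n\rfloor$ points on the $n$-th roots of unity, weighted by the squared Vandermonde determinant. The periodization of $a$ is a trigonometric polynomial of degree at most $\omega n$. For $k\le c/\omega$, the sum defining the $2k$-th moment of its linear statistic has degree less than $n$ in each variable. It therefore equals the corresponding integral over the eigenvalues of a Haar matrix in $U(m)$.

By \cite[Theorem 2.1]{DE}, joint moments of the traces of powers of such a matrix, of total degree at most $m$, are those of independent complex Gaussians, the $j$-th having variance $j$. Letting $n\to\infty$, the moments of $\sum a_j(\eta_j-\varrho)$ up to order $c/\omega$ are Gaussian. The variance is
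\[\frac1{4\pi^2}\int|\theta||\hat a(\theta)|^2d\theta\le C\|f\|^2.\]
Markov's inequality with $k\approx cA^2/\|f\|^2$ proves (b). This value of $k$ is allowed because $A\le r^{1/5}$.

(c) By Hadamard's inequality, $\eta$ vanishes on $k$ given sites of a line with probability at most $(1-\varrho)^k$. So, except with probability $e^{-cr^{1/20}}$, there is no free segment longer than $r^{1/20}$.

For smaller $k$, split the segments of length $k$ on a line into $k$ classes of $O(r/k)$ disjoint ones. By a union bound over subsets, a class contains more than $\sqrt r+Cr(1-\varrho)^k/k$ free segments with probability at most $e^{-\sqrt r}$. Summing over classes, lengths and lines gives $\cJ_R(B_r)\le Ce^{-cR}r^2+Cr^{9/5}$, with the required probability. \qed

\end{document}
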